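# Almost Full, Almost EFX for Any Number of Agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every fair-division instance with additive valuations has a $(1-\varepsilon)$-EFX allocation that leaves at most $\mathrm{poly}(1/\varepsilon)$ goods unallocated. The bound depends on neither the number of agents $n$ nor the number of goods. The best previous bound was $O(\sqrt{n/\varepsilon})$, which is the limit of the rainbow-cycle method. The allocation can be found in expected polynomial time.

## 1. Introduction

A set $M$ of $m$ indivisible goods is to be divided among agents $N=\{1,\dots,n\}$. Agent $i$ has a monotone valuation $v_i:2^M\to\mathbb R_{\ge0}$ with $v_i(\emptyset)=0$. It is *additive* if $v_i(S)=\sum_{g\in S}v_i(g)$. We write $S+g$ and $S-g$ for $S\cup\{g\}$ and $S\setminus\{g\}$.

An *allocation* is a tuple $(X_1,\dots,X_n)$ of disjoint bundles, which need not cover $M$. It is *$\alpha$-EFX* if
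$$v_i(X_i)\ge\alpha\, v_i(X_j-g)\qquad\text{for all }i,j\in N\text{ and all }g\in X_j .$$
The case $\alpha=1$ is envy-freeness up to any good, or EFX [7].

### Previous results

Complete EFX allocations exist for three additive agents [9] and need not exist for submodular agents [2]. For four or more additive agents the question is open. For complete allocations with any number of additive agents, the best known factor is $\alpha=1/\sqrt2$ [13].

A main line of attack asks how few goods must be left unallocated. Chaudhury, Kavitha, Mehlhorn and Sgouritsa [11] showed that $n-1$ suffice for EFX. Berger, Cohen, Feldman and Fiat [5] reduced this to $n-2$ for additive agents, and to a single good for four agents. Mahara [12] extended the bound $n-2$ to monotone valuations.

For $(1-\varepsilon)$-EFX with additive valuations, sublinear bounds were obtained through the rainbow cycle number.

| Source | Unallocated goods, for fixed $\varepsilon$ |
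|---|---|
| Chaudhury, Garg, Mehlhorn, Mehta, Misra [10] | $O(n^{4/5})$ |
| Berendsohn, Boyadzhiyska, Kozma [4] | $n^{2/3+o(1)}$ |
| Akrami et al. [1]; Chashm Jahan et al. [8] | $O(\sqrt{n\log n})$ |
| Sivashankar [14] | $O(\sqrt n)$ |
| **This paper** | $O(1)$ |

Sivashankar's bound is $O(\sqrt{n/\varepsilon})$, and he shows that the rainbow-cycle reduction cannot give a better one.

### New results

We remove the dependence on $n$.

**Theorem 1.** *For every $\varepsilon\in(0,1/2]$, every instance with additive valuations has a $(1-\varepsilon)$-EFX allocation with $O(\varepsilon^{-18})$ unallocated goods. The implied constant is absolute. For rational valuations, a randomized algorithm finds such an allocation in expected time polynomial in the input size and $1/\varepsilon$.*

The starting point is a short argument that gives an exact result for a different class. Call a valuation *$b$-demand* if every set has a subset of at most $b$ goods with the same value.

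**Theorem 2.** *If all valuations are monotone and $b$-demand, there is an EFX allocation with at most $b$ unallocated goods.*

Theorem 1 does not settle the exact EFX conjecture. Both theorems bound only the number of unallocated goods. Unlike in [5, 11], these goods may be envied, and we do not obtain the Nash welfare guarantees of [10, 14]. We have not optimized the exponent 18, and Theorem 1 improves on [14] only when $n$ is large compared with $1/\varepsilon$.

### Method

The proof of Theorem 2 keeps $n+1$ bundles for $n$ agents and discards the spare one at the end. With additive valuations, the spare bundle may contain many goods. We therefore maintain a spare that *many* agents are willing to take, so that any of many bundles can be the one left out.

We add unallocated goods to these bundles while preserving this freedom (Lemma 3). If a bundle cannot absorb the goods, we build from it a new spare with many takers (Lemma 4). Once few goods remain, we discard one of these bundles if it is small. If all of them are large, we break up the spare and spread it thinly over the others.

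We use three known ideas:

- The exchange of minimal envied sets comes from [11].
- The requirement that any bundle can be left out comes from fair division with a secretive agent [15, 3]. Lemma 3 plays the role of the "universally despised bundle" lemma of [3].
- Our variance estimate is the standard Efron–Stein argument for self-bounding functions [6].

## 2. Discarding one bundle

*Proof of Theorem 2.* Start with empty bundles, and call the set of unallocated goods the pool. While some agent envies the pool, choose an inclusion-minimal subset $Z$ of the pool that some agent envies. Give $Z$ to such an agent and return her old bundle to the pool.

Nobody envies a proper subset of $Z$, so the allocation stays EFX. Each step raises one utility and lowers none, so the process ends. If it makes no step, all valuations are zero and any complete allocation is EFX.

Otherwise, suppose that in the last step agent $j$ exchanged $Y$ for $Z$. The final pool $P$ contains $Y$ and is envied by nobody. Give $j$ the set $P$ in place of $Z$, and discard $Z$.

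No other agent envies $P$. Agent $j$ satisfied her EFX inequalities when she held $Y\subseteq P$, and the other bundles have not changed since. So the allocation is EFX.

Finally, $v_j(Z-g)\le v_j(Y)<v_j(Z)$ for every $g\in Z$. Hence $|Z|\le b$. ∎

## 3. Targets, safe sets and stars

From now on all valuations are additive.

**Parameters.** Put $\eta=1/\lceil 17/\varepsilon\rceil$ and
$$\lambda=1+\eta,\qquad \Lambda=1+9\eta,\qquad c_1=1+11\eta,\qquad c_2=1+15\eta,$$
$$k=\eta^{-2},\qquad L=2k\Big(\frac4\eta+1\Big),\qquad p=\frac{\eta^5}{20},\qquad q=\frac{16}{p\eta^2},$$
$$\delta=\frac{\eta^2}{2kq},\qquad h=\frac{2L}{\delta},\qquad s=kh+1 .$$
The numbers $k,L,q,h,s$ are integers, $q\le s$, and $ks=O(\varepsilon^{-18})$. Since $\eta\le1/17$,
$$\lambda^2\le1+3\eta,\qquad \frac{\Lambda}{1-\eta}\le c_1,\qquad c_2+\eta<2,\qquad \frac{4\delta}{\eta^4}\le p,\qquad (L+2k+2)p\le\frac1{2k}. \tag{1}$$

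**Targets.** Let $a_i$ be half the smallest positive value that agent $i$ assigns to a good, or $1$ if $v_i\equiv0$. Each agent has a *target* $t_i\in\{a_i,\lambda a_i,\lambda^2a_i,\dots\}$. To *raise* a target is to multiply it by $\lambda$. We measure values relative to the current targets:
$$u_i(S)=v_i(S)/t_i .$$
Agent $i$ is *idle* if $t_i=a_i$. She *accepts* a set $S$ if she is idle or $u_i(S)\ge1$. An agent who accepts some set has $t_i\le\max\{a_i,v_i(M)\}$. Every agent will always accept some set, so only finitely many raises can occur.

**Safe sets.** A good $g$ is *tiny for $i$* if $u_i(g)\le\delta$. Write $u_i(S)=\tau_i(S)+\beta_i(S)$, where $\tau_i$ is the contribution of the goods tiny for $i$ and $\beta_i$ is the contribution of the others.

- A set $S$ is *flat* if $\beta_i(S)\le c_1$ and $u_i(S)\le c_2$ for all $i$.
- A set $S$ is *safe* if it is flat, or if $|S|\le s$ and $u_i(S-g)\le c_2$ for all $i$ and all $g\in S$.

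Both properties pass to subsets and survive raises. A safe set with more than $s$ goods is flat.

**Observation.** *Suppose that every agent accepts her bundle, and that every bundle $S$ is safe or satisfies $u_i(S)\le c_2+\eta$ for all $i$. Then the allocation is $(1-\varepsilon)$-EFX.*

Indeed, $v_i(X_j-g)\le(1+16\eta)t_i$ for all $i,j$ and $g\in X_j$. If $i$ is idle, the right side is less than $2a_i$, so $v_i(X_j-g)=0$. Otherwise $v_i(X_i)\ge t_i$, and $1/(1+16\eta)\ge1-\varepsilon$.

**Stars.** A star is a spare bundle with several slightly different versions. Formally, a *star of order $\ell$* consists of a *kernel* $K\subseteq M$, distinct agents $i_1,\dots,i_\ell$ called *takers*, and *petals* $B_1,\dots,B_\ell\subseteq M$. For every $r$ we require:

- $|B_r|\le s$, and the *version* $K\cup B_r$ is safe;
- $i_r$ is idle or $u_{i_r}(K\cup B_r)\ge\lambda$.

Petals may overlap each other and the kernel. The star is *strong* if $u_{i_r}(K\cup B_r)\ge\lambda^2$ for every $r$.

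A *configuration* consists of targets, an allocation in which every bundle is safe and accepted by its owner, and a star made of unallocated goods. Its order is the order of its star, and it is strong if its star is.

## 4. A matching lemma

Let $G$ be a bipartite graph between a set $A$ of agents and a set $D$ of *rooms*, with $|D|=|A|+1$. Call $G$ *flexible* if, for every $d\in D$, it has a matching of $A$ onto $D-d$. By Hall's theorem, this holds exactly when $|\Gamma(S)|\ge|S|+1$ for every nonempty $S\subseteq A$, where $\Gamma$ denotes the neighbourhood.

**Lemma 3.** *Let $G$ be flexible. Suppose some edges are marked and every room has a marked edge. Then there is a nonempty $S\subseteq A$ such that $G$ stays flexible when all unmarked edges at agents of $S$ are deleted.*

*Proof.* We use induction on $|A|$. There is a marked edge, so $A\ne\emptyset$. Let $T\subseteq A$ be an inclusion-minimal nonempty set with $|\Gamma(T)|=|T|+1$. Such a set exists because $A$ satisfies this equality. The subgraph $G_T$ on $T\cup\Gamma(T)$ is flexible. In any matching of $A$, the agents of $T$ occupy all rooms of $\Gamma(T)$ but one.

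*Case 1: every room of $\Gamma(T)$ has a marked edge to $T$.* Then some $a\in T$ has two marked edges. Delete the unmarked edges at $a$.

We check that $G_T$ stays flexible. Sets avoiding $a$ are unaffected, and $\{a\}$ still has two neighbours. If $\{a\}\subsetneq T'\subseteq T$, then $T'-a$ has at least $|T'-a|+2=|T'|+1$ neighbours, by the minimality of $T$.

Thus in any matching of $A$ we can rematch $T$ to the same rooms without using deleted edges. So $S=\{a\}$ works.

*Case 2: otherwise.* Some room of $\Gamma(T)$ then has a marked edge to $A\setminus T$. Form $G'$ by deleting $T$ and merging $\Gamma(T)$ into one room. Mark an edge of $G'$ if one of its preimages is marked. Every room of $G'$ has a marked edge.

A matching of $A$ onto $D-d$ sends at most one agent of $A\setminus T$ into $\Gamma(T)$, and none if $d\in\Gamma(T)$. Hence $G'$ is flexible. Induction gives a nonempty set $S\subseteq A\setminus T$ for $G'$.

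Given $d\in D$, take a matching of $A\setminus T$ in $G'$ that misses the image of $d$ and uses only marked edges at $S$. Lift it to $G$, lifting marked edges to marked edges. Exactly one room of $\Gamma(T)$ is now used or equal to $d$. Match $T$ to the other rooms of $\Gamma(T)$. So $S$ works for $G$. ∎

## 5. A bundle absorbs goods or yields a star

The next lemma is where the dependence on $n$ disappears. Targets are fixed throughout this section.

**Lemma 4.** *Let $R$ be flat, let $Y$ be disjoint from $R$ with $u_i(Y)\le2$ for all $i$, and let $j$ be an agent. Then at least one of the following holds.*

**(a)** *There is a strong star of order $2k$ made of goods of $R\cup Y$. Agent $j$ is not a taker, and the goods of $Y$ used by the star have total $u_j$-value at most $\eta$.*

**(b)** *There is $H\subseteq Y$ with $|H|\le h$ such that:*

- **(b1)** *$u_i(R+g)\le\max\{c_1,\;u_i(R)+\delta\}$ for all $i$ and all $g\in Y\setminus H$;*
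- **(b2)** *if $Z$ contains each good of $Y\setminus H$ independently with probability $1/k$, then with probability at least $1-\frac1{2k}$ all agents $i$ have $u_i(R\cup Z)\le c_2+\eta$.*

### 5.1 Random kernels

Note that $u_i(R\cup Y)\le4$ for all $i$. For $Q\subseteq N$, let $Y_Q$ consist of the goods of $Y$ that are tiny for every agent of $Q$, and put $U_Q=R\cup Y_Q$. Then
$$|Y\setminus Y_Q|\le 2|Q|/\delta,\qquad\text{and}\qquad \beta_i(U_Q)=\beta_i(R)\le c_1\ \text{ for } i\in Q. \tag{2}$$

For $\theta\in[0,1]$, let $C_\theta\subseteq U_Q$ contain each good of $R$ with probability $\theta$ and each good of $Y_Q$ with probability $\theta/k$, all independently. For $G\subseteq N$ and $C\subseteq U_Q$, define
$$F^Q_G(C)=\max\{u_i(C\cup B):\ i\in G,\ B\subseteq U_Q,\ |B|\le q\},\qquad f^Q_G(\theta)=\mathbb E\,F^Q_G(C_\theta),$$
with $F^Q_\emptyset=0$. We omit $Q$ when it is clear, omit $G$ when $G=N\setminus Q$, and write $f_i$ for $f_{\{i\}}$. We need four facts.

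**(F1)** *For every $G$ and $\theta$, $\Pr\big[|F_G(C_\theta)-f_G(\theta)|\ge\eta\big]\le p$.*

Let $(i,B)$ attain $F_G(C)$, and let $x\in C$. If $|B+x|\le q$, then $F_G(C-x)=F_G(C)$. Otherwise let $y$ be the good of $B+x$ that $i$ values least, and use the pair $(i,B+x-y)$ for $C-x$. This loses at most $u_i(y)$. In both cases,
$$0\le F_G(C)-F_G(C-x)\le\min\{u_i(x),4/q\}.$$

The Efron–Stein inequality [6, Theorem 3.1] gives $\operatorname{Var}W\le\sum_x\mathbb E(W-W_x)^2$ whenever $W$ is a function of independent variables and each $W_x$ is a function of all of them except the $x$-th. Hence
$$\operatorname{Var}F_G(C_\theta)\le\mathbb E\sum_{x\in C_\theta}\big(F_G(C_\theta)-F_G(C_\theta-x)\big)^2\le\frac4q\cdot4=p\eta^2 .$$
Chebyshev's inequality gives (F1).

**(F2)** *$f(1-\eta)\ge(1-\eta)f(1)$.*

Obtain $C_{1-\eta}$ from $C_1$ by keeping each good with probability $1-\eta$, and use the pair $(i,B)$ that attains $F(C_1)$. If $Q=N$, both sides are zero.

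**(F3)** *For a single agent $i$, $|f^Q_i(\theta)-f^Q_i(\theta')|\le4|\theta-\theta'|$. Also, $f^Q_i\ge f_i^{Q'}$ whenever $Q\subseteq Q'$.*

For $\theta\le\theta'$, couple the random sets so that $C_\theta\subseteq C_{\theta'}$. The added goods have expected $u_i$-value at most $4(\theta'-\theta)$. The second claim follows from $U_{Q'}\subseteq U_Q$.

**(F4)** *For $i\in Q$, each of the following inequalities fails with probability at most $p$:*
$$\tau_i(C_\theta)\le\theta\,\tau_i(R)+3\eta^2,\qquad\qquad u_i(C_\theta\cap Y)\le3\eta^2 .$$

The left sides have means at most $\theta\tau_i(R)+2\eta^2$ and $2\eta^2$. Each is a sum of independent terms in $[0,\delta]$ with total mean at most $4$, so its variance is at most $4\delta$. Apply Chebyshev's inequality and (1).

### 5.2 Sampling a star

**Claim.** *Suppose $j\in Q$, $|Q|\le L$, $\theta\le1-\eta$ and $f(\theta)\le\Lambda+\eta$. Suppose also that $G_1,\dots,G_{2k}\subseteq N\setminus Q$ are disjoint and $f_{G_r}(\theta)\ge\Lambda-5\eta$ for each $r$. Then (a) holds.*

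*Proof.* By (F1), (F4) and (1), with probability at least $1-(L+2k+2)p\ge1/2$ the set $K=C_\theta$ satisfies all of the following:

- $F(K)\le\Lambda+2\eta=c_1$;
- $F_{G_r}(K)\ge\Lambda-6\eta\ge\lambda^2$ for every $r$;
- $\tau_i(K)\le(1-\eta)\tau_i(R)+3\eta^2$ for every $i\in Q$;
- $u_j(K\cap Y)\le3\eta^2$.

Take such a $K$ as the kernel. Let the taker $i_r$ and the petal $B_r$ attain $F_{G_r}(K)$. The takers are distinct and differ from $j$, and each values her version at $\lambda^2$ or more.

We check that each version $V=K\cup B_r$ is flat. For $i\notin Q$ we have $u_i(V)\le F(K)\le c_1$. For $i\in Q$, (2) gives $\beta_i(V)\le\beta_i(R)\le c_1$, and
$$\begin{aligned}
u_i(V)&\le\beta_i(R)+(1-\eta)\tau_i(R)+3\eta^2+q\delta\\
&\le(1-\eta)u_i(R)+\eta\beta_i(R)+4\eta^2\\
&\le(1-\eta)c_2+\eta c_1+4\eta^2=c_2 .
\end{aligned}$$
Finally, the goods of $Y$ in the star have $u_j$-value at most $3\eta^2+2kq\delta=4\eta^2\le\eta$. ∎

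### 5.3 Proof of Lemma 4

We run stages $r=1,\dots,L$, starting from $Q_1=\{j\}$. Stage $r$ either proves the lemma or selects an agent $i_r\notin Q_r$ and sets $Q_{r+1}=Q_r+i_r$. Thus $|Q_r|=r\le L$.

Consider stage $r$ and put $Q=Q_r$. The function $f$ is continuous and $f(0)=F(\emptyset)$. So at least one of the following four cases applies, and we may use any that does.

**Case I: $F(\emptyset)\ge\Lambda$.** Choose $B_r\subseteq U_Q$ inclusion-minimal subject to $|B_r|\le q$ and $u_i(B_r)\ge\Lambda$ for some $i\notin Q$. Select that agent as $i_r$.

The set $B_r$ is safe. Agents outside $Q$ value its proper subsets below $\Lambda$, and by (2) agents in $Q$ value it at most $c_1+q\delta\le c_2$.

**Case II: $f(1-\eta)\le\Lambda$.** We prove (b) with $H=Y\setminus Y_Q$. By (2), $|H|\le h$. By (F2) and (1), $f(1)\le c_1$. Note that $C_1$ is distributed as $R\cup Z$.

Let $g\in Y_Q$. If $i\notin Q$, then $u_i(R+g)\le F(C_1)$ for every outcome of $C_1$, so $u_i(R+g)\le f(1)\le c_1$. If $i\in Q$, then $g$ is tiny for $i$. This proves (b1).

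By (F1) and (F4), with probability at least $1-(L+1)p\ge1-\frac1{2k}$ we have $F(R\cup Z)\le c_1+\eta$ and $u_i(Z)\le3\eta^2\le\eta$ for all $i\in Q$. Since $u_i(R)\le c_2$, this proves (b2).

**Case III: some $\theta\le1-\eta$ has $|f(\theta)-\Lambda|\le\eta$, and $f_i(\theta)\ge\Lambda-4\eta$ for some $i\notin Q$.** Select $i_r=i$ and record $\theta_r=\theta$.

**Case IV: some $\theta\le1-\eta$ has $|f(\theta)-\Lambda|\le\eta$, and $f_i(\theta)\le\Lambda-3\eta$ for all $i\notin Q$.** We prove (a). For $G\subseteq N\setminus Q$, let
$$\pi(G)=\Pr[F_G(C_\theta)\ge\Lambda-2\eta].$$
The function $\pi$ is monotone and subadditive, and $\pi(N\setminus Q)\ge1-p$ by (F1).

Call $G$ *heavy* if $\pi(G)>p$. By (F1), a heavy set has $f_G(\theta)>\Lambda-3\eta$. So no singleton is heavy, and therefore every inclusion-minimal heavy set has $\pi(G)\le2p$.

Take a maximal family of disjoint minimal heavy sets, and let $z$ be its size. The remaining agents of $N\setminus Q$ do not form a heavy set, so $1-p\le2pz+p$. Since $(4k+2)p\le1$, this gives $z\ge2k$. The Claim now gives (a).

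**After $L$ stages.** Suppose every stage used Case I or Case III. Split $[0,1]$ into $4/\eta$ intervals of length $\eta/4$. Group the Case III stages by the interval containing $\theta_r$, and let the Case I stages form one further group. Since $L=2k(4/\eta+1)$, some group contains $2k$ stages.

If these are Case I stages, their agents $i_r$ and sets $B_r$ form a strong star with empty kernel. Its goods in $Y$ have $u_j$-value at most $2kq\delta\le\eta$. So (a) holds.

Otherwise let $r$ be the earliest of the $2k$ stages. For each stage $r'$ among them, $i_{r'}\notin Q_r$, and (F3) gives
$$f^{Q_r}_{i_{r'}}(\theta_r)\ \ge\ f^{Q_{r'}}_{i_{r'}}(\theta_r)\ \ge\ f^{Q_{r'}}_{i_{r'}}(\theta_{r'})-\eta\ \ge\ \Lambda-5\eta .$$
The Claim, applied to $Q_r$, $\theta_r$ and these $2k$ singletons, gives (a). ∎

## 6. Existence

**Lemma 5.** *Given a configuration of order $2k$ with targets $t$, at least one of the following exists:*

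1. *a $(1-\varepsilon)$-EFX allocation with at most $5ks$ unallocated goods;*
2. *a strong configuration of order $2k$ with targets $t'\ge t$, where $t'\ne t$ if the given configuration is strong.*

The lemma implies the existence part of Theorem 1. If $n\ge2k$, start with all agents idle, all bundles empty, and a star with any $2k$ takers and empty kernel and petals. Apply the lemma repeatedly. From the second application on, outcome 2 raises a target. Targets are bounded, so outcome 1 eventually occurs.

If $n<2k$, use [10, Theorem 1]. It finds in polynomial time a $(1-\varepsilon)$-EFX allocation with at most $64(n/\varepsilon)^{4/5}$ unallocated goods, which is $O(\varepsilon^{-3})$ here.

We prove Lemma 5 in three steps.

### Step 1: Remove valuable small sets from the pool

We maintain a set $J$ of at most $k$ agents, initially empty. Besides her bundle, each $i\in J$ has a private *reserve* $V_i$, which is safe and satisfies $|V_i|\le s$ and $u_i(V_i)\ge\lambda$. The *pool* $P$ consists of the goods outside the bundles, the reserves and the star.

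Repeat the following while some $W\subseteq P$ with $|W|\le s$ has $u_i(W)\ge\lambda^2$ for some agent $i$. Choose an inclusion-minimal such $W$ and a corresponding agent $i$. By minimality, $W$ is safe. Remove $W$ from the pool and proceed by cases.

- If $i\in J$, return $X_i$ to the pool, set $X_i:=V_i$ and $V_i:=W$, and raise $t_i$.
- If $i\notin J$ and $|J|=k$, return $X_i$ to the pool, set $X_i:=W$, and raise $t_i$.
- If $i\notin J$ and $|J|<k$, add $i$ to $J$ with $V_i:=W$. If now $|J|=k$, dissolve the star and return its goods to the pool.

The requirements on bundles and reserves are preserved. Each iteration raises a target or enlarges $J$, so the process ends.

We now obtain a star of order $k$. If $|J|=k$, use the empty kernel, the takers $J$ and the petals $V_i$. If $|J|<k$, only agents of $J$ have had their targets raised. In that case keep the old kernel and $k$ old takers outside $J$, with their petals.

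Let $K$ be the kernel of this star. Let $E$ be the union of the reserves and, if the old star was not dissolved, all its petals. Then $|E|\le3ks$, and every good lies in a bundle, in $K$, in $E$ or in $P$. Moreover,
$$u_i(W)<\lambda^2\le2\qquad\text{for all } i\text{ and all } W\subseteq P \text{ with } |W|\le s. \tag{3}$$
From here on the pool only shrinks and targets only rise, so (3) persists.

Call the process *quiet* as long as the given configuration was strong and no target has been raised. While the process is quiet, the current star is strong.

### Step 2: Distribute the pool

There are $n+1$ rooms. Room $0$ holds the star and has $k$ versions. Room $d\ge1$ has the single version $X_d$.

- Agent $i$ *accepts* room $d\ge1$ if she accepts $X_d$. She *likes* it if $u_i(X_d)\ge\lambda$.
- Agent $i$ *accepts* room $0$ if she is idle or some version has $u_i\ge\lambda$. She *likes* it if some version has $u_i\ge\lambda^2$.

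An agent accepts every room she likes, and still accepts it after one raise of her target.

We maintain a set $A$ of agents and the corresponding set of rooms $D=A\cup\{0\}$, with three invariants:

- all versions are safe, and different rooms have disjoint goods;
- the acceptance graph between $A$ and $D$ is flexible;
- every agent $i\notin A$ accepts room $i$.

Initially $A$ is the set of $k$ takers. Each accepts both her own room and room $0$, so the graph is flexible.

**Assignments.** For $d\in D$, a *$d$-assignment* matches $A$ onto $D-d$ in the acceptance graph and leaves the other agents in their own rooms. The occupant of room $0$, if there is one, receives her best version. This gives an allocation of safe, accepted bundles that uses no good of $P$ or of room $d$.

For $d\ne0$, we choose a $d$-assignment when needed and write $j_d$ for its occupant of room $0$. While the process is quiet, we choose it so that $j_d$ likes room $0$.

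This choice is possible. While the process is quiet, the takers like room $0$, and Rule 1 below ensures that every other agent of $A$ likes a room that entered $D$ before her own. Move agent $d$ to such a room, then move that room's owner in the same way, and continue until someone moves to room $0$.

**Exit.** We will apply Lemma 4 with $R$ a version of a room $d\in D$ and with $j=j_d$, or with $j$ arbitrary if $d=0$. We will have either $Y\subseteq P$, or $d\ne0$ and $Y=K$. While the process is quiet we will always have $d\ne0$. Whenever alternative (a) occurs, we stop as follows.

Take the $d$-assignment. If $Y=K$, delete from $j$'s bundle the goods used by the new star. Her bundle stays safe, and unless she is idle its $u_j$-value is at least $\lambda-\eta=1$. This allocation and the new star form a strong configuration of order $2k$.

If the process is quiet, $j$'s bundle has $u_j$-value at least $\lambda^2-\eta\ge\lambda$, so we also raise $t_j$. The new star stays strong because $j$ is not a taker. In all cases we have outcome 2.

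**The loop.** While $|P|\ge s$, apply the first applicable rule.

*Rule 1: some agent $i\notin A$ likes a room $d\in D$.* Add agent $i$ to $A$ and room $i$ to $D$. The graph stays flexible. To leave an old room empty, keep $i$ in room $i$. To leave room $i$ empty, put $i$ in room $d$ and use an old matching that misses $d$.

*Rule 2: every room of $D$ is liked by an agent of $A$.* Mark the edges along which an agent likes a room, and take the set $S$ given by Lemma 3. Raise the targets of the agents in $S$. Their marked edges remain acceptance edges, so the graph stays flexible.

*Rule 3: otherwise.* Some room $d\in D$ is liked by nobody. In particular, $d\ne0$ if the process is quiet. Every version $R$ of room $d$ has $u_i(R)<\lambda^2$ for all $i$, so it is flat.

Choose $Y\subseteq P$ with $|Y|=s$. By (3), we may apply Lemma 4 to $Y$ and each of the at most $k$ versions $R$. If (a) occurs, exit.

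Otherwise, since $s>kh$, some $g\in Y$ lies outside all the sets $H$. Move $g$ from $P$ to $X_d$, or to $K$ if $d=0$. By (b1), each enlarged version has value at most $\max\{c_1,\lambda^2+\delta\}=c_1$ for every agent, so it is flat. The value of a room never decreases, so the invariants persist.

Each rule enlarges $A$, raises a target or shrinks $P$. So we either exit or reach $|P|<s$.

### Step 3: Dispose of the spare

Suppose first that $|K|\le s$, or that $|X_d|\le s$ for some $d\in D-0$. Take a $0$-assignment or a $d$-assignment, respectively. It is $(1-\varepsilon)$-EFX by the Observation. It leaves at most $|P|+|E|+s\le5ks$ goods unallocated, so we have outcome 1.

Otherwise $K$ and all $X_d$ with $d\in D-0$ are safe sets with more than $s$ goods. They are therefore flat, and in particular $u_i(K)\le2$ for all $i$. Since $|A|\ge k$, we can choose distinct rooms $d_1,\dots,d_k\in D-0$. For each $r$, apply Lemma 4 with $R=X_{d_r}$, $Y=K$ and $j=j_{d_r}$. If (a) occurs, exit.

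If not, we obtain sets $H_1,\dots,H_k\subseteq K$. Colour the goods of $K$ independently and uniformly with $1,\dots,k$. Let $Z_r$ consist of the goods of colour $r$ outside $H_r$. By (b2) and a union bound, with probability at least $1/2$,
$$u_i(X_{d_r}\cup Z_r)\le c_2+\eta\qquad\text{for all } i\text{ and all } r .$$

Fix such a colouring. Take a $0$-assignment and add $Z_r$ to the bundle in room $d_r$, for every $r$. The result is $(1-\varepsilon)$-EFX by the Observation. Its unallocated goods lie in $P\cup E\cup H_1\cup\dots\cup H_k$, so there are at most $s+3ks+kh\le5ks$ of them. This is outcome 1, and Lemma 5 is proved. ∎

## 7. Running time

The total number of raises is at most $\sum_i\log_\lambda\big(\max\{a_i,v_i(M)\}/a_i\big)$, which is polynomial in the input size and $1/\varepsilon$. So Lemma 5 is applied polynomially many times. Within one application, every iteration without a raise enlarges $J$, enlarges $A$, or shrinks $P$ in Step 2. The total number of iterations is therefore polynomial.

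The sets $W$ in Step 1, the sets $B_r$ in Case I and the values $F_G(C)$ are found by sorting and greedy deletion. To find $T$ in Lemma 3, compute for each agent the smallest minimizer of the submodular function $|\Gamma(S)|-|S|$ among sets containing her. Then take the smallest of these sets.

It remains to implement Lemma 4. Case I can be tested exactly, so suppose it fails. Since $0\le F\le4$, the coupling in (F3) shows that $f$ is $4m$-Lipschitz. By sampling, estimate $f$ and all $f_i$ to within $\eta/10$ on a grid in $[0,1-\eta]$ of spacing at most $\eta/(40m)$. Polynomially many samples make the error probability exponentially small.

- If no estimate of $f$ is within $\eta/2$ of $\Lambda$, then $f$ never equals $\Lambda$ on $[0,1-\eta]$. Since $f(0)<\Lambda$, Case II applies.
- Otherwise we have a point $\theta$ with $|f(\theta)-\Lambda|\le\eta$. Comparing the estimates of $f_i(\theta)$, for $i\notin Q$, with $\Lambda-3.5\eta$ identifies Case III or Case IV.

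The groups in Case IV need not be computed. It suffices to sample $K$, check the three upper bounds listed in the Claim, and look for $2k$ agents $i\notin Q$ with $F_{\{i\}}(K)\ge\lambda^2$. Each trial succeeds with probability at least $1/2$, as does each colouring in Step 3.

The final allocation can be verified in polynomial time. Restarting after a failure or a polynomial timeout gives expected polynomial running time. This completes the proof of Theorem 1. ∎

## 8. Open problems

Can the unallocated goods in Theorem 1 also be made unenvied? Can the bound be made independent of $\varepsilon$? An instance has only finitely many allocations, so the second question asks whether exact EFX is always possible for additive valuations after discarding a constant number of goods.
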